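\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\PP}{\boldsymbol{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Res}{\operatorname{Res}}

\title[Non-integrability of geodesic flows on algebraic surfaces]
{Lightlike points and non-integrability of geodesic flows
on algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

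\begin{document}
\begin{abstract}
The complexification of an algebraic surface in a Riemannian space
form resembles a mixed type surface: its induced metric degenerates
along a curve of \emph{lightlike points}. We study the behavior of
first integrals of the geodesic flow at this curve, and show that an
isolated zero of the \emph{lightlike singular curvature} excludes
all integrals which are polynomial or rational in the velocities.
This yields a converse of Jacobi's theorem: a non-singular
algebraic surface in general position at infinity has
integrable geodesic flow if and only if it is a plane or a quadric.
Moreover, on a general surface of degree at least three, every
geodesic either is an algebraic curve or satisfies no algebraic
differential equation of the first order.
\end{abstract}
\maketitle

\section{Introduction}

Consider a surface in the Euclidean $3$-space defined by a polynomial
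equation. We call it \emph{integrable} if, on some open piece
$\Sigma$, the geodesic flow has a first integral which is not a
function of the energy and is a quotient of two functions real
analytic near the zero section of $T\Sigma$. This covers integrals
which are polynomial or rational in the velocities, of any degree,
with analytic coefficients. The piece $\Sigma$ may be arbitrarily
small. Quadrics are integrable by Jacobi's theorem \cite{Jacobi}.
The subject of this paper is the converse. We approach it through the
complex points of the surface at which the induced metric degenerates.

\subsection{Motivation}

The question of which algebraic surfaces are integrable goes back to
Liouville and Riemann, and was taken up again by Kozlov \cite{Koz2}.
The known obstructions are of two types.
\begin{itemize}
\item
Topological obstructions exclude global analytic integrals on closed
surfaces of genus greater than one \cite{Koz1}, and on certain
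non-compact algebraic surfaces \cite{Koz2}. They say nothing about
convex surfaces, or about integrals on a small piece.
(See also \cite{Jaoui} for algebraic manifolds of negative curvature.)
\item
Differential Galois theory applies when a particular geodesic is
explicitly known, usually by symmetry. In this way, Waters
\cite{Waters} settled Kozlov's problem on the cubic $x_1x_2x_3=1$, and
Combot and Waters \cite{CW} treated several homogeneous families.
\end{itemize}
Kruglikov and Matveev \cite{KM} proved that a generic smooth metric
has no non-trivial polynomial integral, even locally. This does not
decide the question for algebraic surfaces of a given degree.

Much more is known about the analogous problem for planar billiards.
Bolotin \cite{Bolotin} characterized conics by polynomial
integrability under a non-singularity assumption, which was removed by
the works of Bialy and Mironov \cite{BM} and Glutsyuk \cite{Glu}. The
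principle that inflection points of a complex curve obstruct
integrability is central there, and appears in Tabachnikov's work
\cite{Tab} on outer billiards. A surface has no boundary, so one must
first find a curve to which such a principle can be applied.

This curve is suggested by the work of Honda, Saji and Teramoto
\cite{HST} on mixed type surfaces in Lorentzian $3$-manifolds. They
treat the lightlike points as singular points of the induced metric,
single out the points \emph{of the first kind}, and introduce there
the \emph{lightlike singular curvature} $\kappa_L$. By expanding the
Gaussian curvature across the lightlike curve, they show that its
boundedness forces $\kappa_L$ to vanish. We apply this method to the
complexification of a Riemannian surface, and expand a first integral
instead of the curvature. Its leading coefficient turns out to contain
a \emph{negative} power of $\kappa_L$. Thus the zeros of $\kappa_L$
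take over the role of the inflection points.

\subsection{Statement of results}

We treat the three space forms at the same time. Fix
$\ep\in\{0,1,-1\}$, write $x=(x_0,x')\in\C\times\C^3$, and set
\[
  Q(x):=x_0^2+\ep\,x'\cdot x',
\]
where the dot product is complex bilinear. The space form $M^3(\ep)$
is the component of $\{Q=1\}\subset\R^4$ containing $(1,0,0,0)$. The
surface $A:=\{Q=0\}\subset\C\PP^3$ is called the \emph{absolute}. For
$\ep=0$, it is the plane at infinity $x_0=0$, counted once.

Let $P$ be an irreducible real homogeneous polynomial of degree $d$
which has a non-singular zero in $M^3(\ep)$, and set
$S:=\{P=0\}\subset\C\PP^3$. We say that $S$ is integrable if its real
part in $M^3(\ep)$ is integrable in the above sense. Denoting partial
derivatives by subscripts, we set
\begin{equation}\label{eq:lambda}
  \lambda:=\ep P_0^2+P_1^2+P_2^2+P_3^2,\qquad
  \Delta:=\det(P_{ij})_{0\le i,j\le3}.
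\end{equation}
A non-singular point of $S$ is called \emph{lightlike} (resp.\
\emph{parabolic}) if $\lambda=0$ (resp.\ $\Delta=0$) there. We denote
by $LD$ the curve $S\cap\{\lambda=0\}$.

\begin{introtheorem}\label{thm:A}
Suppose that $S$ is non-singular, and that the three surfaces $S$,
$\{\lambda=0\}$ and $A$ meet transversally. Then $S$ is integrable if
and only if $d\le2$.
\end{introtheorem}

In the Euclidean case, the transversality concerns only the leading
form $f(x'):=P(0,x')$. It means that the plane curves $f=0$ and
$\nabla f\cdot\nabla f=0$ have $2d(d-1)$ distinct common points. For
instance, no surface
\[
  x_1^4+x_2^4+x_3^4+(\text{terms of lower degree})=0
\]
without complex singular points is integrable
(Example \ref{ex:quartic}). The hypotheses of Theorem \ref{thm:A}
define a non-empty Zariski open set in each degree
(Remark \ref{rem:open}). To our knowledge, non-integrability was not
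previously known on such a set for any $d\ge3$.

Theorem \ref{thm:A} follows from a criterion which involves a single
point, and allows $S$ to have arbitrary singularities elsewhere. In
Definition \ref{def:tame}, we introduce the class of \emph{tame}
lightlike points. It contains every point of the first kind near which
$\kappa_L$ is not identically zero.

\begin{introtheorem}\label{thm:B}
If $S$ is integrable, then no tame lightlike point of $S$ is
parabolic. In particular, $\kappa_L$ has no isolated zero at a
lightlike point of the first kind.
\end{introtheorem}

The same method excludes even a single algebraic relation between the
position and the direction of geodesics. Let $\pi:\PP(TS)\to S$ be the
bundle of complex tangent directions.

\begin{introtheorem}\label{thm:C}
Suppose that $S$ is non-singular, that $d\lambda\ne0$ on $T_pS$ for
every $p\in LD$, and that $LD$ meets $\{\Delta=0\}$ transversally at
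some point. Then an irreducible algebraic surface in $\PP(TS)$ which
is invariant under the geodesic flow either is $\pi^{-1}(LD)$ or
consists of null directions. Hence, every real geodesic either lies on
an algebraic curve or has Zariski dense lift to $\PP(TS)$.
\end{introtheorem}

These hypotheses hold for a general surface of each degree $d\ge3$
(Remark \ref{rem:open}). The non-singularity in Theorem \ref{thm:A}
cannot be omitted, since Euclidean cones are flat. We do not classify
the singular integrable surfaces, which include the surfaces of
revolution of higher degree, and we do not know whether the
transversality in Theorem \ref{thm:A} can be dropped.

\subsection{Organization of this paper}

In Section \ref{sec:prelim}, we write the geodesic equation in a
projective form, define the lightlike points of the first kind, and
continue first integrals to $S\setminus LD$. In Section
\ref{sec:first}, we extend them across the points of the first kind
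(Proposition \ref{prop:cross}) and determine their leading
coefficients (Proposition \ref{prop:transport}). Theorems \ref{thm:B}
and \ref{thm:A} are proved in Section \ref{sec:tame}, and Theorem
\ref{thm:C} in Section \ref{sec:invariant}, which ends with examples.

\section{Algebraic surfaces as mixed type surfaces}\label{sec:prelim}

From now on we assume $d\ge2$; a plane has constant curvature and is
integrable. Since $\lambda>0$ at the non-singular real points in
$M^3(\ep)$, the set $LD$ is a curve. It contains the singular points of
$S$, and $S\setminus LD$ is connected. We write $P''$ and $P'''$ for
the second and third derivatives of $P$ as multilinear forms.

\subsection{The geodesic equation}

Set $N:=(\ep P_0,P_1,P_2,P_3)$, so that $dP(N)=\lambda$. On the
manifold
\[
  \mathcal T:=\{(x,v)\in\C^4\times\C^4\,;\,
  P(x)=0,\ dP_x\ne0,\ dP_x(v)=0\},
\]
we consider the quadratic forms
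\[
  g:=(x_0v'-v_0x')\cdot(x_0v'-v_0x')+\ep\,(x'\times v')\cdot(x'\times v'),
  \qquad h:=P''(v,v),
\]
and use the same letters for the associated bilinear forms. If
$\ep\ne0$, then $\ep g=Q(x)Q(v)-Q(x,v)^2$ and
$Q(N,\cdot)=\ep\,dP$. In all cases, $g$ restricts to the first
fundamental form on $\{Q=1\}$, and $g(v,N)=0$ holds on $\mathcal T$.
Since $P''(x,\cdot)=(d-1)\,dP$, both $g$ and $h$ are unchanged by
$v\mapsto v+tx$.

The vector field
\[
  \X:=v\cdot\partial_x-\frac{h}{\lambda}\,N\cdot\partial_v
\]
is tangent to $\mathcal T$, and $\X g=0$. We say that a function $F$ on
$\mathcal T$ has \emph{weight} $k$ if it is homogeneous of degree $k$
in each of $x$ and $v$, and is unchanged by $v\mapsto v+tx$. Thus $g$
has weight $2$, and the functions of weight $0$ are the functions on
$\PP(TS)$. Since
$[x\cdot\partial_v,\X]=x\cdot\partial_x-v\cdot\partial_v$, the function
$\X F$ is also unchanged by $v\mapsto v+tx$. A geodesic of the real
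surface satisfies $\ddot x+(h/\lambda)N\in\R x$. Hence a function $F$
of weight $k$ is a first integral if and only if $\X F=0$.

For local computations, take any affine chart $\{e(x)=1\}$, where $e$
is a linear form, and represent tangent vectors by $v$ with $e(v)=0$.
Then $\X F$ is the derivative $\dot F$ of $F$ along the solutions of
\begin{equation}\label{eq:geod}
  \ddot x=-\frac{h(\dot x,\dot x)}{\lambda}\,n,\qquad n:=N-e(N)\,x.
\end{equation}
This is the geodesic equation of an affine connection which is
holomorphic off $LD$, \emph{also at the points of the absolute}.

\begin{lemma}\label{lem:identities}
In an affine chart, the following hold at the non-singular points of
$S$.
\begin{itemize}
\item[(i)] $d\lambda(v)=2P''(n,v)$ for every tangent vector $v$.
\item[(ii)] $(\lambda h)^{\textstyle\cdot}=\lambda P'''(v,v,v)$.
\item[(iii)] Locally, $\Delta$ is a non-vanishing multiple of
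$\det h$. If $\Delta\ne0$ and $\{e_1,e_2\}$ is an $h$-orthogonal basis
of the tangent plane, then
\[
  d\log\Delta(v)=\sum_{i=1}^2\frac{P'''(v,e_i,e_i)}{h(e_i,e_i)}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:lambda}, we have $d\lambda(v)=2P''(N,v)$, and (i) follows
from $P''(x,v)=0$. By \eqref{eq:geod},
$\dot h=P'''(v,v,v)-2(h/\lambda)P''(n,v)$, which together with (i)
gives (ii).

By Euler's identities, $\Delta$ is on $S$ a non-zero constant multiple
of the determinant of the bordered matrix
$B=\left(\begin{smallmatrix}P''&dP\\ dP&0\end{smallmatrix}\right)$
of the chart. This gives the first assertion of (iii). If
$\Delta\ne0$, choose $Z$ with $dP(Z)=1$ and $P''(Z,e_i)=0$. In the
basis $\{e_1,e_2,Z\}$, the matrix $B^{-1}$ is the direct sum of
$h^{-1}$ and
$\left(\begin{smallmatrix}0&1\\1&-P''(Z,Z)\end{smallmatrix}\right)$.
The second block contributes $2P''(v,Z)=0$ to
$\operatorname{tr}(B^{-1}dB(v))$, and the formula follows.
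\end{proof}

For $d=2$, the identity (ii) is Joachimsthal's integral \cite{Joa}.

\subsection{Lightlike points}

At a lightlike point $p$, the vector $n$ is tangent to $S$, and
$g(n,\cdot)=0$. So $n$ plays the role of the null vector of
\cite{HST}.

\begin{lemma}\label{lem:rank}
If $g$ vanishes on the tangent plane at a lightlike point $p$, then
$p\in A$ and $n(p)=0$.
\end{lemma}

\begin{proof}
Off $A$, the ambient metric is non-degenerate and has no totally
isotropic $2$-plane. So $p\in A$. If $\ep\ne0$, then
$\ep g=-Q(x,v)^2$. Hence $Q(x,\cdot)$ is proportional to $dP$, that
is, $N\in\C x$. If $\ep=0$, then $g=v_0^2\,x'\cdot x'$. Either $v_0$
vanishes on the tangent plane, and $N=0$; or $x'$ and $N'$ are
orthogonal null vectors in $\C^3$, and so $N\in\C x$.
\end{proof}

Following \cite[Proposition 2.6]{HST}, a lightlike point is said to be
\emph{of the first kind} if
\[
  \mu:=h(n,n)=\tfrac12\,d\lambda(n)\ne0.
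\]
Near such a point, $LD$ is a regular curve transversal to $n$, and $g$
has rank one on it. Let $T$ be a tangent vector of $LD$ with
$g(T,T)=1$, and set $\kappa:=h(T,T)$. Since $h(n,T)=0$ by Lemma
\ref{lem:identities} (i), $\Delta$ is a non-vanishing multiple of
$\kappa\mu$ along $LD$. For a parametrization $\gamma$ of $LD$, we have
$dP(\gamma'')=-h(\gamma',\gamma')$. Thus $\kappa$ is, up to a
non-vanishing factor, the lightlike singular curvature $\kappa_L$ of
\cite{HST}. Its zeros are exactly the parabolic points.

\begin{definition}\label{def:tame}
A lightlike point $p$ is called \emph{tame} if $g$ does not vanish on
$T_pS$, and $\mu\Delta$ is not identically zero on any local branch of
$LD$ at $p$.
\end{definition}

A tame point may be a singular point of $LD$. However, $\lambda$ has no
multiple factor in the local ring of $S$ at such a point.

\subsection{Continuation of first integrals}

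By a \emph{rational integral} on an open set $U\subset S$, we mean a
meromorphic function $R$ on $\pi^{-1}(U)$ with $\dot R=0$. It is a
rational function of the fiber coordinate with meromorphic
coefficients.

If $S$ is integrable, then it has a non-constant rational integral on
some open subset of $S\setminus LD$. Indeed, let $I$ be an integral as
in the introduction, and expand $I(x,tv)=\sum_jt^jI_j(x,v)$. Each $I_j$
is a first integral, rational and homogeneous of degree $j$ in $v$.
Since $I$ is not a function of $g$, one of the $I_j^2/g^j$ is
non-constant, and we complexify it.

A meromorphic function $\varphi(x,y)$ is rational in $y$ of degree at
most $k$, with coefficients meromorphic in $x$, if and only if the
Wronskian with respect to $y$ of the functions $y^i$, $y^i\varphi$
$(0\le i\le k)$ vanishes identically. Hence,
\begin{equation}\label{eq:persist}
  \text{rationality in the fiber coordinate persists under analytic
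  continuation.}
\end{equation}

\begin{lemma}\label{lem:continue}
A rational integral can be continued along every path in
$S\setminus LD$.
\end{lemma}

\begin{proof}
Let $R$ be defined near $q$, and let $\phi_t$ be the flow of
\eqref{eq:geod}. Take a ball $B_0\subset T_qS$ which the exponential
map sends biholomorphically onto a neighborhood $B$ of $q$. Regard $R$
as a function on the tangent bundle. Then $R\circ\phi_{-1}$ is
meromorphic near the connected set $\phi_1(B_0)$, which is the image of
a section over $B$, and coincides with $R$ near the zero vector at $q$.
By \eqref{eq:persist}, it gives an extension of $R$ to $B$. Since the
size of $B$ can be taken locally uniform in $q$, the assertion follows.
\end{proof}

\section{Behavior of first integrals at lightlike points of the first
kind}\label{sec:first}

Let $p$ be a lightlike point of the first kind. Write
$n=\eta+\lambda Z$, where $Z$ is a holomorphic vector field with
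$dP(Z)=1$. Then $\eta$ is tangent to $S$ and transversal to $LD$. Take
coordinates $(u,s)$ centered at $p$ such that $s=\lambda$ and
$du(\eta)=0$. On $LD$, Lemma \ref{lem:identities} (i) gives
$\eta=2\mu\,\partial_s$ and
\[
  2\mu\,h=\tfrac12\dot s^2+\kappa_0(u)\,\dot u^2,
\]
where $\kappa_0$ is a non-vanishing multiple of $\kappa$. So
\eqref{eq:geod} is written as
\begin{equation}\label{eq:normal}
  \ddot u=q_1(\dot u,\dot s),\qquad
  \ddot s=-\frac1s\Bigl(\frac{\dot s^2}{2}+\kappa_0\dot u^2\Bigr)
          +q_2(\dot u,\dot s),
\end{equation}
where $q_1$, $q_2$ are quadratic forms with holomorphic coefficients.
Throughout this section, we assume $\Delta(p)\ne0$, that is,
$\kappa_0(0)\ne0$. By a \emph{form of degree $k$}, we mean a
homogeneous polynomial of degree $k$ in the velocity with holomorphic
coefficients.

\subsection{Extension across the lightlike curve}

Suppose that $G=s^m\Phi+(\text{higher order terms in }s)$, where
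$\Phi\ne0$ is a homogeneous rational function of $(\dot u,\dot s)$
depending on $u$. By \eqref{eq:normal}, the coefficient of $s^{m-1}$ in
$\dot G$ is
$m\dot s\,\Phi-(\frac12\dot s^2+\kappa_0\dot u^2)\,\partial_{\dot s}\Phi$.
It vanishes if and only if
\begin{equation}\label{eq:leading}
  \Phi(u;1,y)=b(u)\,(y^2+2\kappa_0)^m
\end{equation}
for some function $b$.

The following proof uses the known fact that geodesics pass through
points of the first kind as cusps (cf.\ \cite{KK, Rem}).

\begin{proposition}\label{prop:cross}
Let $U$ be a small bidisc centered at $p$. Every multi-valued rational
integral on $U\setminus LD$ is single-valued and extends to a rational
integral on $U$.
\end{proposition}

\begin{proof}
Set $s=\rho^2$, and use $z:=\dot u/(\rho\dot s)$ as a fiber coordinate.
By \eqref{eq:normal},
$(\rho\dot s)^{\textstyle\cdot}=-\kappa_0\dot u^2/\rho+\rho\,q_2$.
Hence the geodesics satisfy
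\[
  \frac{du}{d\rho}=2\rho^2z,\qquad
  \frac{dz}{d\rho}=2q_1(\rho z,1)+2\rho\,\kappa_0z^3-2\rho z\,q_2(\rho z,1).
\]
This system is holomorphic at $\rho=0$. Fix a small $\rho_1\ne0$ and a
branch $R$ of the integral near $\rho=\rho_1$. By following the
solutions to $\rho=\rho_1$, we extend $R$ meromorphically to
$|\rho|<2|\rho_1|$, for $u$ and $z$ small. By \eqref{eq:persist}, $R$
is rational in $\dot s/\dot u$ with coefficients meromorphic in
$(u,\rho)$.

Since \eqref{eq:normal} is invariant under $\rho\mapsto-\rho$, the part
of $R$ which is odd in $\rho$ is also a first integral. If it were
non-zero, its order $m$ in $s$ would be half an odd integer. Then
\eqref{eq:leading} would not be rational in $y$, because
$\kappa_0\ne0$. So $R$ is even in $\rho$, which proves the assertion.
\end{proof}

\subsection{The leading coefficient}

The next proposition is the key to this paper. We allow a factor
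$\alpha$, so that it applies to the numerator and the denominator of a
rational integral.

\begin{proposition}\label{prop:transport}
Let $G\not\equiv0$ be a form of even degree $k$ near $p$ such that
$\dot G=\alpha(v)\,G$, where $\alpha$ is a holomorphic $1$-form. Let
$m\ge0$ be the order of $G$ along $LD$. Then $2m\le k$, and there is a
holomorphic function $a\not\equiv0$ on $LD$ such that
\begin{equation}\label{eq:transport}
  \frac{G}{\lambda^m}=a\,h^mg^{k/2-m},\qquad
  \frac{da}{a}+\frac{3m}{4}\,\frac{d\Delta}{\Delta}=\alpha
\end{equation}
hold along $LD$.
\end{proposition}

\begin{proof}
The term $\alpha G$ has order at least $m$, so the leading coefficient
of $G$ has the form \eqref{eq:leading}. This gives $2m\le k$ and the
first identity. Extending $a$ to a neighborhood of $p$, we can write
\[
  G=a\,(\lambda h)^mg^{k/2-m}+\lambda^{m+1}\Psi,
\]
where $\Psi$ is a form of degree $k$. We substitute this into
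$\dot G=\alpha G$, and use $\dot g=0$ and Lemma \ref{lem:identities}
(ii). Dividing by $\lambda^m$ and setting $\lambda=0$, we obtain
\begin{equation}\label{eq:next}
  \bigl(\beta(v)\,h^m+m\,a\,h^{m-1}P'''(v,v,v)\bigr)g^{k/2-m}
  +(m+1)\,d\lambda(v)\,\Psi-h\,(n\cdot\partial_v)\Psi=0,
\end{equation}
where $\beta:=da-a\alpha$. Now set $v=T+tn$. Then
\[
  g=1,\qquad h=\kappa+\mu t^2,\qquad d\lambda(v)=2\mu t=\partial_th,
\]
and \eqref{eq:next} becomes
\begin{equation}\label{eq:exact}
  \frac{\beta(v)}{h^2}+m\,a\,\frac{P'''(v,v,v)}{h^3}
  =\frac{\partial}{\partial t}\Bigl(\frac{\Psi}{h^{m+1}}\Bigr).
\end{equation}
Therefore, the left hand side has no residue at the two roots
$\pm t_0$ of $h$. The same is true of its even part in $t$, which is
\[
  \frac{\beta(T)}{h^2}
  +m\,a\,\frac{P'''(T,T,T)+3t^2P'''(T,n,n)}{h^3}.
\]
The residue $r:=\Res_{t_0}dt/h=1/(2\mu t_0)$ is a non-zero constant
multiple of $(\kappa\mu)^{-1/2}$. Differentiating with respect to
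$\kappa$ and $\mu$, we have
\[
  \Res_{t_0}\frac{dt}{h^2}=\frac{r}{2\kappa},\qquad
  \Res_{t_0}\frac{dt}{h^3}=\frac{3r}{8\kappa^2},\qquad
  \Res_{t_0}\frac{t^2dt}{h^3}=\frac{r}{8\kappa\mu}.
\]
Hence,
\[
  \beta(T)+\frac{3m}{4}\,a
  \Bigl(\frac{P'''(T,T,T)}{\kappa}+\frac{P'''(T,n,n)}{\mu}\Bigr)=0.
\]
By Lemma \ref{lem:identities} (iii), the sum in parentheses is
$d\log\Delta(T)$, and we obtain the second identity.
\end{proof}

\subsection{Invariant webs}

If $D$ is a form, then so is $\lambda\dot D$. Suppose that
\begin{equation}\label{eq:darboux}
  \lambda\dot D=\ell\,D
\end{equation}
for a form $\ell$ of degree one, and that $D$ does not vanish
identically on $LD$. Setting $s=0$ and $(\dot u,\dot s)=(1,y)$, we have
$-(\frac12y^2+\kappa_0)\,\partial_yD=\ell D$. Hence,
\begin{equation}\label{eq:roots}
  D(u,0;1,y)=b(u)\,(y-y_0)^{m_+}(y+y_0)^{m_-}
  \qquad\bigl(y_0:=\sqrt{-2\kappa_0}\,\bigr),
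\end{equation}
where the integers $m_\pm\ge0$ are determined by $\ell$. If
$m_+=m_-=m$, then $\ell=-m\,d\lambda$ holds on $LD$.

\begin{lemma}\label{lem:cofactor}
Let $D_1$, $D_2$ be forms which satisfy \eqref{eq:darboux} with the
same $\ell$ and do not vanish identically on $LD$. If their resultant
is not identically zero, then $\ell=0$ on $LD$.
\end{lemma}

\begin{proof}
It suffices to show that $m_\pm=0$. Suppose, for instance, that
$m_+>0$. Near a general point of $LD$, the equation $D_i=0$ has a root
$y=Y_i(u,s)$ which is a Puiseux series in $s$, with coefficients
holomorphic in $u$, such that $Y_i(u,0)=y_0(u)$. Its graph is invariant
under the flow. So \eqref{eq:normal} yields
\[
  \partial_uY_i+Y_i\,\partial_sY_i
  =-\frac1s\Bigl(\frac{Y_i^2}{2}+\kappa_0\Bigr)
   +q_2(1,Y_i)-Y_i\,q_1(1,Y_i).
\]
By assumption, $Y_1-Y_2=c(u)s^r+\cdots$ with $r>0$ and $c\not\equiv0$.
Subtracting the two equations and comparing the coefficients of
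$s^{r-1}$, we get $r\,y_0c=-y_0c$, which is a contradiction.
\end{proof}

\section{Behavior of first integrals at tame lightlike points}
\label{sec:tame}

\begin{theorem}\label{thm:local}
Suppose that there is a non-constant rational integral on some open
subset of $S\setminus LD$. Then $\Delta(p)\ne0$ holds at every tame
lightlike point $p$.
\end{theorem}

\begin{proof}
Take a small ball $U\subset S$ centered at $p$, and let
$\gamma_1,\dots,\gamma_l$ be the branches of $LD$ in $U$. We may assume
that each $\gamma_i$ is parametrized by a disc, and that
$\mu\Delta\ne0$ on $\gamma_i\setminus\{p\}$.

By Lemma \ref{lem:continue}, we have a non-constant multi-valued
rational integral $R$ on $U\setminus LD$. The fundamental group of
$U\setminus LD$ is generated by meridians of the branches. So, by
Proposition \ref{prop:cross}, $R$ is single-valued and extends to
$U\setminus\{p\}$. Its coefficients extend meromorphically to $p$ by
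Levi's theorem. Replacing $R$ by $R^2$ and shrinking $U$, we can write
$R=D_1/D_2$, where $D_1$, $D_2$ are forms of even degree $k$ which are
relatively prime in the factorial ring $\mathcal O_{S,p}[v]$. After a
M\"obius transformation of $R$, we may also assume that neither of them
vanishes identically on any $\gamma_i$.

Since $D_2\,\lambda\dot D_1=D_1\,\lambda\dot D_2$, both forms satisfy
\eqref{eq:darboux} with the same $\ell$. By Lemma \ref{lem:cofactor},
$\ell$ vanishes on every branch. As $\lambda$ has no multiple factor,
$\alpha:=\ell/\lambda$ is a holomorphic $1$-form on $U$, and
$\dot D_j=\alpha D_j$ holds.

We apply Proposition \ref{prop:transport} to $D_j$ with $m=0$. On
$\gamma_i$, it gives
\[
  D_j=c_{ij}\exp\Bigl(\int_p\alpha\Bigr)\,g^{k/2}
\]
with constants $c_{ij}\ne0$. Since $g$ does not vanish at $p$, these
constants do not depend on $i$. Hence there is a constant $c$ such that
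$G:=D_1-cD_2$ vanishes on all the branches. We have $G\not\equiv0$ and
$\dot G=\alpha G$.

Let $m\ge1$ be the smallest of the orders of $G$ along the branches,
and let $\gamma$ be a branch on which it is attained. Then
$G/\lambda^m$ is holomorphic on $U$. On $\gamma\setminus\{p\}$,
Proposition \ref{prop:transport} gives
\[
  \frac{G}{\lambda^m}=a\,h^mg^{k/2-m},\qquad
  a^4\Delta^{3m}=c'\exp\Bigl(4\int_p\alpha\Bigr)\qquad(c'\ne0).
\]
Let $\|\cdot\|$ be a norm on the coefficients of forms, and write
$\lesssim$ for an inequality up to a constant factor near $p$ on
$\gamma\setminus\{p\}$. The norm of a product of forms is comparable to
the product of their norms, and $\|g\|$ is bounded away from zero.
Since $G/\lambda^m$ is bounded, we obtain
$\|h\|^m\lesssim|a|^{-1}\lesssim|\Delta|^{3m/4}$. Together with Lemma
\ref{lem:identities} (iii), this yields
\[
  \|h\|\lesssim|\Delta|^{3/4}\lesssim\|h\|^{3/2}.
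\]
As $h\ne0$ on $\gamma\setminus\{p\}$, it follows that $\|h\|$ is
bounded away from zero, and then so is $|\Delta|$. Therefore
$\Delta(p)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
As we saw in Section \ref{sec:prelim}, an integrable surface satisfies
the hypothesis of Theorem \ref{thm:local}. A point of the first kind at
which $\kappa_L$ has an isolated zero is tame and parabolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We first show that every point of $LD\cap A$ is of the first kind. At
such a point $x$, the common kernel of $dP$, $d\lambda$ and the
differential of the equation of $A$ is $\C x$, by transversality. The
vector $N$ is tangent to $S$, since $\lambda=0$. It is also tangent to
$A$, since $Q(x,N)=\ep\,dP(x)=0$ if $\ep\ne0$, and $N_0=0$ if $\ep=0$.
If $d\lambda(N)=2\mu$ were zero, we would have $N\in\C x$. Then
$d\lambda=2P''(N,\cdot)$ would be a multiple of $dP$, which is a
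contradiction.

In particular, $n\ne0$ on $LD\cap A$. By Lemma \ref{lem:rank}, $g$
vanishes at no point of $LD$. Let $C$ be an irreducible component of
$LD$. Since $C$ meets $A$, we have $\mu\not\equiv0$ on $C$. Suppose
that $\Delta\equiv0$ on $C$. Then $h(T,T)=h(T,n)=0$ at a general point
of $C$, that is, $P''(T,\cdot)$ is proportional to $dP$. So the Gauss
map $[P_0:\dots:P_3]$ is constant on $C$. This is impossible, because
the $P_i$ are forms of positive degree without a common zero on $S$.
Thus, every point of $LD$ is tame.

If $d\ge3$, then $\Delta$ has degree $4(d-2)>0$, and so it has a zero
on $LD$. By Theorem \ref{thm:B}, $S$ is not integrable. If $d=2$, then
$\lambda h$ has weight $2$ and is a first integral by Lemma
\ref{lem:identities} (ii). It vanishes on $LD$ while $g$ does not, so
it is not a function of the energy.
\end{proof}

\begin{remark}
The proofs use only the complexification. Hence the results also hold
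for mixed type algebraic surfaces in the Lorentz--Minkowski $3$-space,
with the sign of $P_3^2$ in \eqref{eq:lambda} reversed. For geodesics
of the integrable case $d=2$ in that setting, see \cite{GKT}.
\end{remark}

\section{Invariant algebraic surfaces and examples}
\label{sec:invariant}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The curve $LD$ is non-singular and connected, hence irreducible. Let
$p$ be a point at which it meets $\{\Delta=0\}$ transversally. Since
$h$ has rank at most one at $p$, the equality $h(n,n)=0$ would imply
$d\lambda=2h(n,\cdot)=0$. So $p$ is of the first kind, and $\kappa_0$
has a simple zero there.

Let $Y\ne\pi^{-1}(LD)$ be an irreducible invariant algebraic surface.
The preimage of a curve other than $LD$ is not invariant. So $Y$
projects onto $S$. Squaring its local equations, we obtain forms $D_i$
of even weight $k>0$ on an open covering of $S$, such that
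$D_i=f_{ij}D_j$ with non-vanishing holomorphic functions $f_{ij}$. The
invariance means that $\lambda\dot D_i=\ell_iD_i$.

Let $D$ be one of these forms near $p$. A loop around $p$ in $LD$
interchanges $y_0$ and $-y_0$. So $m_+=m_-=m$ holds in
\eqref{eq:roots}, and $\ell=-m\,d\lambda$ on $LD$. Hence
$G:=\lambda^mD$ satisfies $\dot G=\alpha G$ with $\alpha$ holomorphic
at $p$. By Proposition \ref{prop:transport}, we have
$D=a\,h^mg^{k/2-m}$ on $LD$, where $|a|$ is comparable to
$|\Delta|^{-3m/4}$. Since $h$ and $g$ do not vanish at $p$ and $D$ is
bounded, $m=0$ follows.

Thus $\ell_i$ vanishes on $LD$ near $p$, and then everywhere on $LD$ by
irreducibility. The holomorphic $1$-forms $\alpha_i:=\ell_i/\lambda$
satisfy $\alpha_i-\alpha_j=d\log f_{ij}$. They define a holomorphic
connection on the line bundle $\{f_{ij}\}$, whose real Chern class
therefore vanishes. Since $S$ is simply connected, this bundle is
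trivial and $S$ has no non-zero holomorphic $1$-form. So we may take
$D$ to be globally defined, and then $\dot D=0$. As $p$ is tame and
parabolic, Theorem \ref{thm:local} shows that $D/g^{k/2}$ is constant.
Hence $Y\subset\{g=0\}$.

Finally, the Zariski closure of the lift of a real geodesic is
irreducible and invariant, and is not contained in
$\{\lambda g=0\}$. So its dimension is $1$ or $3$.
\end{proof}

\begin{remark}\label{rem:open}
We check that our hypotheses hold for general $P$. They are given by
algebraic conditions which are stable under perturbation, so it
suffices to find one complex example.

For Theorem \ref{thm:A} with $\ep=0$, take a non-singular plane curve
$f=0$. The function $\nabla f\cdot\nabla f$ is the pull-back of the
equation of a conic by the Gauss map of this curve. Hence its zeros on
the curve are simple after a general linear change of coordinates.
These zeros satisfy $x'\cdot x'\ne0$, since $g$ does not vanish there.
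So, for a small parameter $\ep\ne0$, each of them splits into two
transversal intersection points, with $x_0=\pm\sqrt{-\ep\,x'\cdot x'}$.
Rescaling $x_0$, we obtain examples for $\ep=\pm1$.

For Theorem \ref{thm:C}, recall that the parabolic curve of a general
surface of degree $d\ge3$ is non-singular \cite{MS}. The curve $LD$ is
the preimage of a quadric under the Gauss map of $S$. By Kleiman's
theorem \cite{Kleiman}, after a general projective transformation of
$S$, it is non-singular and transversal to the parabolic curve.
\end{remark}

\begin{example}\label{ex:quartic}
Let $\ep=0$ and $f=x_1^d+x_2^d+x_3^d$ with $d=3$ or $4$. The gradients
of $f$ and $\nabla f\cdot\nabla f$ are parallel only at points whose
non-zero coordinates have the same $(d-2)$-th power, and $f\ne0$ at
such points. So Theorem \ref{thm:A} applies to every non-singular
surface with leading form $f$. For $d=4$, this family contains closed
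convex surfaces without any symmetry. No open piece of them is
isometric to a piece of a quadric or of a surface of revolution.
\end{example}

\begin{example}
Theorem \ref{thm:B} does not require any condition at infinity.
Consider the Lam\'e surface
\[
  a_1x_1^d+a_2x_2^d+a_3x_3^d=1\qquad(d\ge3,\ a_1a_2a_3\ne0)
\]
in the Euclidean space, on which $\Delta$ is a constant multiple of
$(x_1x_2x_3)^{d-2}$. Let $\zeta$ be one of the $2d-2$ roots of
$a_2^2+a_3^2\zeta^{2d-2}=0$. If $a_2+a_3\zeta^d\ne0$, then the surface
has a lightlike point of the form $(0,t,\zeta t)$, which is an isolated
zero of $\Delta$ on $LD$. It is of the first kind if
$a_2-a_3\zeta^{d-2}\ne0$. Each of these two conditions excludes at most
$\gcd(d,2)$ roots, and $2\gcd(d,2)<2d-2$. Therefore, none of these
surfaces is integrable.
\end{example}

\begin{thebibliography}{99}

\bibitem{BM}
M.~Bialy and A.E.~Mironov,
{\it Angular billiard and algebraic Birkhoff conjecture},
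Adv.\ Math.\ {\bf 313} (2017), 102--126.

\bibitem{Bolotin}
S.V.~Bolotin,
{\it Integrable Birkhoff billiards},
Moscow Univ.\ Mech.\ Bull.\ {\bf 45} (1990), no.~2, 10--13.

\bibitem{CW}
T.~Combot and T.~Waters,
{\it Integrability conditions of geodesic flow on homogeneous Monge
manifolds},
Ergodic Theory Dynam.\ Systems {\bf 35} (2015), 111--127.

\bibitem{GKT}
D.~Genin, B.~Khesin and S.~Tabachnikov,
{\it Geodesics on an ellipsoid in Minkowski space},
Enseign.\ Math.\ {\bf 53} (2007), 307--331.

\bibitem{Glu}
A.~Glutsyuk,
{\it On polynomially integrable Birkhoff billiards on surfaces of
constant curvature},
J.\ Eur.\ Math.\ Soc.\ {\bf 23} (2021), 995--1049.

\bibitem{HST}
A.~Honda, K.~Saji and K.~Teramoto,
{\it Mixed type surfaces with bounded Gaussian curvature in
three-dimensional Lorentzian manifolds},
Adv.\ Math.\ {\bf 365} (2020), 107036.

\bibitem{Jacobi}
C.G.J.~Jacobi,
{\it Note von der geod\"atischen Linie auf einem Ellipsoid und den
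verschiedenen Anwendungen einer merkw\"urdigen analytischen
Substitution},
J.\ Reine Angew.\ Math.\ {\bf 19} (1839), 309--313.

\bibitem{Jaoui}
R.~Jaoui,
{\it Differential fields and geodesic flows II: Geodesic flows of
pseudo-Riemannian algebraic varieties},
Israel J.\ Math.\ {\bf 230} (2019), 527--561.

\bibitem{Joa}
F.~Joachimsthal,
{\it Observationes de lineis brevissimis et curvis curvaturae in
superficiebus secundi gradus},
J.\ Reine Angew.\ Math.\ {\bf 26} (1843), 155--171.

\bibitem{Kleiman}
S.L.~Kleiman,
{\it The transversality of a general translate},
Compositio Math.\ {\bf 28} (1974), 287--297.

\bibitem{KK}
M.~Kossowski and M.~Kriele,
{\it Transverse, type changing, pseudo-Riemannian metrics and the
extendability of geodesics},
Proc.\ Roy.\ Soc.\ London Ser.\ A {\bf 444} (1994), 297--306.

\bibitem{Koz1}
V.V.~Kozlov,
{\it Topological obstacles to the integrability of natural mechanical
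systems},
Soviet Math.\ Dokl.\ {\bf 20} (1979), 1413--1415.

\bibitem{Koz2}
V.V.~Kozlov,
{\it Topology of real algebraic curves and integrability of geodesic
flows on algebraic surfaces},
Funct.\ Anal.\ Appl.\ {\bf 42} (2008), 98--102.

\bibitem{KM}
B.~Kruglikov and V.S.~Matveev,
{\it The geodesic flow of a generic metric does not admit nontrivial
integrals polynomial in momenta},
Nonlinearity {\bf 29} (2016), 1755--1768.

\bibitem{MS}
C.~McCrory and T.~Shifrin,
{\it Cusps of the projective Gauss map},
J.\ Differential Geom.\ {\bf 19} (1984), 257--276.

\bibitem{Rem}
A.O.~Remizov,
{\it Geodesics on 2-surfaces with pseudo-Riemannian metric:
singularities of changes of signature},
Mat.\ Sb.\ {\bf 200} (2009), no.~3, 75--94.

\bibitem{Tab}
S.~Tabachnikov,
{\it On algebraically integrable outer billiards},
Pacific J.\ Math.\ {\bf 235} (2008), 89--92.

\bibitem{Waters}
T.J.~Waters,
{\it Non-integrability of geodesic flow on certain algebraic surfaces},
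Phys.\ Lett.\ A {\bf 376} (2012), 1442--1445.

\end{thebibliography}
\end{document}
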